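\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Res}{\mathcal R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathfrak X}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}

\title{Resonances of a disordered wire and determinantal processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At weak disorder, the resonances of the one-dimensional Anderson model and of the white noise Schr\"odinger operator converge to an explicit determinantal point process; for a semi-infinite white noise wire, their correlation functions are found exactly at every energy.
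\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Resonances}
Let $W$ be a standard Brownian motion, let $h\in\R$, and consider
\begin{equation}\label{eq:H}
H=-\frac{d^2}{dx^2}+h\delta_0+\sqrt2\,\dot W(x)\mathbf 1_{x>0},\qquad -\infty<x<L,
\end{equation}
with a Dirichlet wall at $L\in(0,\infty]$. This is a disordered wire attached to a clean lead through a point barrier. The strength of the noise has been fixed by rescaling $x$, so weak disorder means high energy.

A number $k$ with $\Re k>0>\Im k$ is a \emph{resonance} if $H\psi=k^2\psi$ has a solution which equals $e^{-ikx}$ in the lead and vanishes at the wall (for $L=\infty$, is square integrable at $+\infty$). We write $\Res$ for the set of complex conjugates of the resonances. For $z$ in the upper half-plane $\C_+$, let $\psi$ solve $H\psi=z\psi$ on $(0,L)$ with the above condition at $L$, and let $m(z)=\psi'(0+)/\psi(0)\in\C_+$ be the Weyl function. Then
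\begin{equation}\label{eq:res}
\Res=\{k\in\Q:\ m(k^2)=ik+h\},\qquad \Q=\{\Re k>0,\ \Im k>0\}.
\end{equation}
Solutions of such equations are always counted with multiplicity.

The lattice version of \eqref{eq:H} is the Anderson model
\begin{equation}\label{eq:anderson}
(H\psi)_n=-\psi_{n+1}-\psi_{n-1}+\bigl(h\mathbf 1_{n=0}+\varepsilon\xi_n\mathbf 1_{n\ge1}\bigr)\psi_n,\qquad n\le L,\quad \psi_{L+1}=0,
\end{equation}
where $\xi_n$ are i.i.d.\ real random variables with mean $0$ and variance $1$. Here $m(z)=\psi_1/\psi_0$, where $H\psi=z\psi$ at the sites $n\ge1$, and $\Res$ consists of the solutions of $m(-2\cos k)=e^{ik}+h$ with $0<\Re k<\pi$, $\Im k>0$.

\medskip

The problem is to describe the point process $\Res$. For the Anderson model at fixed disorder, Klopp \cite{Kl} proved Poisson statistics for resonances whose widths decay faster than any power of $L$. These come from states localised far from the opening. For the resonances living within a few localisation lengths of the opening, the literature deals with the mean density. Its inverse proportionality to the width, for narrow resonances, is discussed in \cite{TF,KS,GS}. The whole crossover to broad resonances was derived at weak disorder, by physical arguments, by Fyodorov and Meibohm \cite{FM}; see also \cite{F1}. To our knowledge, no correlation function of order two or more has been found in this regime, even heuristically. We find all of them.

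\subsection{Determinantal processes in the half-plane}
A point process on $\C_+$ is determinantal with kernel $K$ if its correlation functions with respect to the Lebesgue measure $d^2z$ are $\rho_n(z_1,\dots,z_n)=\det[K(z_i,z_j)]_{i,j=1}^n$. Peres and Vir\'ag \cite{PV} showed that the zeros of a power series with i.i.d.\ complex Gaussian coefficients, mapped from the disc to $\C_+$, are determinantal with the Bergman kernel $\frac1\pi\int_0^\infty s\,e^{is(z-\bar w)}ds$. Another example is given by the resonances of a chaotic cavity modelled by the GUE \cite{FK}, where the levels of the closed system are already determinantal. The levels of a long closed wire are Poissonian, and yet its resonances turn out to be described by the following deformation of the Bergman kernel.

\begin{definition}\label{def:X}
For $g\ge0$, $\X_g$ is the determinantal point process on $\C_+$ with kernel
\begin{equation}\label{eq:K}
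K_g(z,w)=\frac1\pi\int_g^\infty\frac{s}{1+s}\,e^{is(z-\bar w)}\,ds .
\end{equation}
\end{definition}

Its existence is part of Lemma \ref{l:det} below.

\subsection{Main results}
Everything rests on an independence property of the Weyl function. For $z=E+iy\in\C_+$, $u\in\R$ and $r>0$, set
\begin{equation}\label{eq:Phi}
\Phi(u,r)=r\Bigl(u+\frac r2\Bigr)^2+\frac{r^3}{12}+Er+\frac{y^2}{r},\qquad
Z(z)=\sqrt\pi\int_0^\infty e^{-r^3/12-Er-y^2/r}\frac{dr}{\sqrt r},
\end{equation}
and define a probability density on $\C_+$ by
\begin{equation}\label{eq:p}
p_z(u+iv)=\frac{y}{Z(z)\,v^2}\,e^{-\Phi(u,\,y/v)} .
\end{equation}

\begin{theorem}\label{t:darboux}
Let $m$ be the Weyl function of \eqref{eq:H} with $L=\infty$. Fix $z\in\C_+$, put $r=\Im z/\Im m(z)$, and define the function $\tilde m$ on $\C_+$ by
\begin{equation}\label{eq:schur}
\frac{\tilde m(\zeta)-r-m(z)}{\tilde m(\zeta)-r-\overline{m(z)}}
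=\frac{\zeta-\bar z}{\zeta-z}\cdot\frac{m(\zeta)-m(z)}{m(\zeta)-\overline{m(z)}} .
\end{equation}
Then $m(z)$ has density $p_z$, the function $\tilde m$ has the same law as $m$, and $\tilde m$ is independent of $m(z)$.
\end{theorem}

The one-energy density \eqref{eq:p} was found by Fyodorov \cite{F2}, also for matrix potentials; the new part is the assertion about $\tilde m$. It is an analogue at complex energy of the Brownian Burke theorem of \cite{MY,OY}. The proof combines time reversal, as in \cite{OY}, with the Darboux--Crum transformation \cite{Cr}.

Applying \eqref{eq:schur} successively at distinct points $z_1,\dots,z_n$ is a form of the Schur--Nevanlinna interpolation algorithm. It expresses $m(z_1),\dots,m(z_n)$ as explicit rational functions of $n$ \emph{independent} random variables with densities $p_{z_1},\dots,p_{z_n}$ and of their conjugates. In particular, the expectation in the next theorem is a $2n$-fold integral of an elementary function, divided by $\prod_jZ(k_j^2)$. Introduce the reflection amplitude $R$ and two deterministic functions:
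\begin{gather*}
R(k)=\frac{ik-m(k^2)}{ik+m(k^2)},\qquad
b_k(\kappa)=\frac{(\kappa-k)(\kappa+\bar k)}{(\kappa+k)(\kappa-\bar k)},\\
f(k)=\frac{2\Re k}{\Im k}\cdot\frac{\exp\bigl(-\frac43\Im (k^3)\bigr)}{Z(k^2)} .
\end{gather*}

\begin{theorem}\label{t:exact}
For the operator \eqref{eq:H} with $L=\infty$ and $h=0$, the resonances are almost surely simple, and the correlation functions of $\Res$ are
\begin{equation}\label{eq:exact}
\rho_n(k_1,\dots,k_n)=\prod_{j=1}^nf(k_j)\prod_{i<j}|b_{k_j}(k_i)|^2\ \E\prod_{j=1}^n|R(k_j)|^2,\qquad k_j\in\Q .
\end{equation}
\end{theorem}

We now turn to weak disorder. Below, $a$ is the wave number near which we look, and $\gamma$ is the inverse localisation length to leading order. There are two regimes:
\begin{itemize}
\item[(C)] the operator \eqref{eq:H}, with $a\to\infty$, $c=a$ and $\gamma=1/(4a^2)$;
\item[(A)] the operator \eqref{eq:anderson}, with fixed $a\in(0,\pi)\setminus\{\pi/2\}$, $\varepsilon\to0$, $c=\sin a$ and $\gamma=\varepsilon^2/(8\sin^2a)$.
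\end{itemize}
In both we assume that $\gamma L\to\infty$, allowing $L=\infty$, and that $h=2c\eta$ for a fixed $\eta\in\R$. The transmission probability of the barrier is then $1/(1+\eta^2)$.

\begin{theorem}\label{t:limit}
In either regime, with $g=\eta^2$,
\[
\Bigl\{\frac{k-a}{\gamma}:\ k\in\Res\Bigr\}\longrightarrow\X_g
\]
in distribution, in the vague topology of point configurations on $\C_+$.
\end{theorem}

The one-point function of $\X_0$ at height $y$ is
\[
\frac1{2\pi y}\Bigl(1-2y\,e^{2y}\int_{2y}^\infty e^{-t}\,\frac{dt}t\Bigr),
\]
which is the formula of \cite{FM} in our units. Since $\lambda^2K_0(\lambda z,\lambda w)$ tends to the Bergman kernel as $\lambda\to\infty$, the broad resonances in $\X_0$ are distributed like the zeros in \cite{PV}.

The proof has two further consequences. The first concerns a wire open at both ends.

\begin{corollary}\label{c:two}
In Theorem \ref{t:limit}, let $L$ be finite and replace the wall by a second clean lead, so that a resonance requires a solution outgoing on both sides. Then the limit is the union of independent copies of $\X_g$ and $\X_0$.
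\end{corollary}

The second gives the joint moments of the reflection amplitude at any number of frequencies.

\begin{corollary}\label{c:moments}
In regime {\rm(C)}, for distinct $z_1,\dots,z_n\in\C_+$ and distinct $w_1,\dots,w_n\in\C_+$,
\[
\lim_{a\to\infty}\E\prod_{j=1}^nR(a+\gamma z_j)\overline{R(a+\gamma w_j)}
=\frac{\det[\pi K_0(z_j,w_l)]_{j,l=1}^n}{\det[i/(z_j-\bar w_l)]_{j,l=1}^n} .
\]
\end{corollary}

\begin{remark}
Theorem \ref{t:darboux} shows that conditioning on a resonance multiplies the reflection amplitude by a Blaschke factor and tilts its law. Blaschke factors play a similar role in \cite{PV}. The link between conditional intensities and determinantal processes is developed in \cite{GY}, and the conditional measures of the Bergman process are found in \cite{Bu}. The Cauchy determinant in our proof can also be seen by formally putting $\beta=0$ in the densities of \cite{Ko}.
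\end{remark}

\begin{remark}
The factor $\prod_j\frac{\Re k_j}{\Im k_j}\prod_{i<j}|b_{k_j}(k_i)|^2$ in \eqref{eq:exact} is the modulus of Schur's Pfaffian at the $2n$ points $k_j,-\bar k_j$. We do not know whether $\Res$ is a Pfaffian process before the limit.
\end{remark}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{t:darboux}]
The equation $H\psi=z\psi$ on $(0,\infty)$ means that
\[
\psi'(x)=\psi'(0)-z\int_0^x\psi+\sqrt2\int_0^x\psi\,dW,
\]
the last integral being defined by parts. It makes sense for every continuous $W$, and Weyl's theory applies to it \cite{EGNT}. The flux $\Im(\psi'\bar\psi)$ has derivative $-y|\psi|^2$. The Weyl disc at $\ell$ is the set of values $\psi'(0)/\psi(0)$ over solutions with non-negative flux at $\ell$. As $\ell\to\infty$ these discs shrink to the point $m(z)$, for all $z$, unless every solution with $z=i$ is square integrable. The latter has probability zero, because the Gram determinants in $L^2(n,n+1)$ of two solutions with Wronskian $1$ are positive and i.i.d.\ in $n$.

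The ratio $\mm=\psi'/\psi$ solves the Riccati equation
\begin{equation}\label{eq:ric}
d\mm=\sqrt2\,dW-(z+\mm^2)\,dx .
\end{equation}
By monotonicity of the flux, \eqref{eq:ric} can be solved backwards on $[0,\ell]$ from any $\mm(\ell)\in\C_+$; the solution stays in $\C_+$, and $\mm(0)$ lies in the Weyl disc. Thus $m(z)$ is the only initial value for which the solution stays in $\C_+$ on all of $[0,\infty)$.

\smallskip
\emph{Time reversal.} Write $\mm=u+iv$, $r=y/v$ and $D=E+u^2-v^2$. Then \eqref{eq:ric} reads
\[
du=\sqrt2\,dW-D\,dx,\qquad v'=-y-2uv .
\]
Differentiating \eqref{eq:Phi}, we find
\begin{equation}\label{eq:ids}
\Phi_u=r^2+2ur=r',\qquad \Phi_r=D+\Phi_u,\qquad \Phi_{uu}=2r .
\end{equation}
Let $\Omega$ be the set of continuous paths $u+iv:[0,\ell]\to\C_+$ satisfying $v'=-y-2uv$. We compare two measures on $\Omega$. For $\mathbb P_\leftarrow$, choose $\mm(\ell)$ with density $p_z$, independently of $W$, and solve \eqref{eq:ric} backwards. For $\mathbb P_\rightarrow$, choose $\mm(0)$ with density $p_z$, independently of a Brownian motion $\tilde W$, and solve forwards with
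\[
du=\sqrt2\,d\tilde W+\hat D\,dx,\qquad \hat D=-D-2\Phi_u,
\]
discarding the paths that explode or leave $\C_+$ by time $\ell$.

Let $\mathbb W(du)$ be the $\sigma$-finite law of a Brownian motion of variance $2$ started from Lebesgue measure. It is invariant under time reversal. A path in $\Omega$ is determined by $u$ and either $v(0)$ or $v(\ell)$, and $dv(0)=e^{2\int u}dv(\ell)$ for fixed $u$; here and below integrals are over $[0,\ell]$. Apply Girsanov's theorem, localised to compact subsets of $\C_+$, and pass to Stratonovich integrals, which change sign under time reversal. The densities of $\mathbb P_\leftarrow$ and $\mathbb P_\rightarrow$ with respect to $\mathbb W(du)\,dv(\ell)$ are, respectively,
\begin{gather*}
p_z(\mm(\ell))\exp\Bigl(-\frac12\int D\circ du-\int\Bigl(\frac{D_u}2+\frac{D^2}4\Bigr)dx\Bigr),\\
e^{2\int u}\,p_z(\mm(0))\exp\Bigl(\frac12\int\hat D\circ du-\int\Bigl(\frac{\hat D_u}2+\frac{\hat D^2}4\Bigr)dx\Bigr).
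\end{gather*}
The logarithm of the second divided by the first is
\[
\log\frac{p_z(\mm(0))}{p_z(\mm(\ell))}-\int\Phi_u\circ du+\int\bigl(4u+2r-\Phi_u(D+\Phi_u)\bigr)dx .
\]
This vanishes, since $\log p_z=-\Phi-2\log v+\mathrm{const}$, $v'/v=-r-2u$, and $\Phi_rr'=\Phi_u(D+\Phi_u)$ by \eqref{eq:ids}. Hence $\mathbb P_\leftarrow=\mathbb P_\rightarrow$, and no path is discarded. Comparing the two equations for $u$, we see that under $\mathbb P_\leftarrow$ the value $\mm(0)$ has density $p_z$ and
\begin{equation}\label{eq:Wtilde}
\tilde W(x)=W(x)+\sqrt2\,\bigl(r(x)-r(0)\bigr)
\end{equation}
is a Brownian motion independent of $\mm(0)$. As $\ell\to\infty$, we have $\mm(0)\to m(z)$, and so the path $\mm$ converges locally uniformly. The same conclusions therefore hold on $[0,\infty)$ for the solution with $\mm(0)=m(z)$, which we use from now on.

\smallskip
\emph{Darboux transformation.} It remains to show that $\tilde m$ is the Weyl function corresponding to $\tilde W$. Fix $\zeta\in\C_+\setminus\{z\}$, and let $\nn$ solve \eqref{eq:ric} at the energy $\zeta$ with $\nn(0)=m(\zeta)$. Define $\tilde\nn(x)$ by
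\begin{equation}\label{eq:schurx}
\frac{\tilde\nn-r-\mm}{\tilde\nn-r-\bar\mm}=\frac{\zeta-\bar z}{\zeta-z}\cdot\frac{\nn-\mm}{\nn-\bar\mm},
\quad\text{that is,}\quad
\tilde\nn=\mm+r+\frac{\bar z-\zeta}{r+\frac{z-\zeta}{\nn-\mm}} .
\end{equation}
If $\psi_z,\psi_\zeta$ are the square integrable solutions equal to $1$ at $x$, then Green's formula gives $\int_x^\infty\psi_\zeta\bar\psi_z=(\nn(x)-\bar\mm(x))/(\zeta-\bar z)$, and likewise for their norms. They are linearly independent, so the Cauchy--Schwarz inequality is strict:
\[
\frac{|\nn-\bar\mm|^2}{|\zeta-\bar z|^2}<\frac{\Im\nn\,\Im\mm}{\Im\zeta\,\Im z}.
\]
Equivalently, both sides of the first equation in \eqref{eq:schurx} have modulus less than $1$. Thus $\tilde\nn$ is continuous and stays in $\C_+$.

We use the following identity. Suppose that $\mm'=q-z-\mm^2$ and $\nn'=q-\zeta-\nn^2$, where $q$ is the derivative of a continuous function. Then $P=(z-\zeta)/(\nn-\mm)$ is $C^1$ where it is finite, and $P'=-P^2+2\mm P+z-\zeta$. It follows that $P-\mm$ solves the Riccati equation with energy $\zeta$ and potential $q-2\mm'$.

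Apply this with $q=\sqrt2\dot W$ to the pairs $(\mm,\nn)$ and $(\mm,\bar\mm)$. We get solutions $\nn_1=P-\mm$ and $\mm_1=-r-\mm$ for the potential $q-2\mm'$, at the energies $\zeta$ and $\bar z$. One more application, to $(\mm_1,\nn_1)$, shows that $\tilde\nn$ solves the Riccati equation with energy $\zeta$ and potential
\[
q-2\mm'-2\mm_1'=q+2r'=\sqrt2\,\frac{d\tilde W}{dx} .
\]
The computation excludes the zeros of $\nn-\mm$. These are isolated, because the derivative there is $z-\zeta$, so the equation extends across them by continuity. Since $\tilde\nn$ stays in $\C_+$, its initial value $\tilde m(\zeta)$ is the Weyl function of $\tilde W$ at $\zeta$.
\end{proof}

The next two theorems use the following form of the Kac--Rice formula.

\begin{lemma}\label{l:KR}
Let $F$ be a random holomorphic function on a domain $U$. Assume that $\log(1+\sup_C|F|)$ is square integrable for every compact $C\subset U$, and that $F(z_0)$ has a bounded density for some $z_0$. Let $\Psi$ be a random continuous function on $U$, bounded by a constant and vanishing outside a fixed compact set. Then
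\[
I(\lambda)=\E\sum_{z:\,F(z)=\lambda}\Psi(z)
\]
is continuous in $\lambda\in\C$, and for continuous compactly supported $\chi$,
\[
\int\chi(\lambda)I(\lambda)\,d^2\lambda=\int_U\E\bigl[\chi(F(z))\,|F'(z)|^2\,\Psi(z)\bigr]d^2z .
\]
\end{lemma}

\begin{proof}
By the Poisson--Jensen formula, the number of non-zero terms in the sum is at most a constant times $\log\sup_C|F-\lambda|-\log|F(z_0)-\lambda|$, for a suitable compact $C$. This is bounded in $L^2$, locally uniformly in $\lambda$. At each fixed $\lambda$ the sum is almost surely continuous, by Hurwitz's theorem. Hence $I$ is continuous. The identity is the area formula combined with Fubini's theorem.
\end{proof}

Spaces of holomorphic functions carry the topology of locally uniform convergence.

\begin{proof}[Proof of Theorem \ref{t:exact}]
Lemma \ref{l:KR} applies to $F(k)=m(k^2)-ik$ on $\Q$. Indeed, $p_z$ is bounded, $|m|\le\mathrm{const}\cdot|m(i)|$ on compact sets because $m$ maps $\C_+$ to itself, and $\log(1+|m(i)|)$ is square integrable by \eqref{eq:p}.

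Let $\tilde m_k$ be given by \eqref{eq:schur} with $z=k^2$, and let $\tilde R_k$ be the reflection amplitude built from it. Take $\Psi(k)=G(k,\tilde R_k)$, where $G$ is bounded, continuous and compactly supported in $k$. Letting $\zeta\to z$ in \eqref{eq:schur} gives
\begin{equation}\label{eq:deriv}
m'(z)=\frac1r\cdot\frac{\tilde m(z)-r-m(z)}{\tilde m(z)-r-\overline{m(z)}},
\end{equation}
where the last fraction has modulus at most $1$. By Theorem \ref{t:darboux} and Lemma \ref{l:KR}, for almost every small $\lambda$,
\begin{equation}\label{eq:I}
I(\lambda)=\int_\Q p_{k^2}(ik+\lambda)\,\E\bigl[|2km'(k^2)-i|^2\,G(k,\tilde R_k)\bigr]d^2k,
\end{equation}
where $m'(k^2)$ stands for \eqref{eq:deriv} with $m(z)$ replaced by $ik+\lambda$, also in $r$. Both sides are continuous in $\lambda$, so \eqref{eq:I} holds at $\lambda=0$.

Suppose that $m(k^2)=ik$. Then $r=2\Im k$, $u=-r/2$, $r+m(k^2)=i\bar k$ and $r+\overline{m(k^2)}=-ik$. Substitution gives
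\[
\Phi=\frac43\Im (k^3),\qquad 2km'(k^2)-i=-\frac{\Re k}{\Im k}\,\tilde R_k(k),\qquad
p_{k^2}(ik)\Bigl(\frac{\Re k}{\Im k}\Bigr)^2=f(k).
\]
Moreover, for $\kappa\ne k$ the M\"obius map $m(\kappa^2)\mapsto\tilde m_k(\kappa^2)$ defined by \eqref{eq:schur} fixes $\pm i\kappa$ and sends $ik$ to $i\bar k$. It therefore acts on $R(\kappa)$ as multiplication by $1/b_k(\kappa)$, that is, $\tilde R_k=R/b_k$. For fixed $k$ the function $\tilde R_k$ has the law of $R$, and so \eqref{eq:I} becomes
\begin{equation}\label{eq:palm}
\E\sum_{k\in\Res}G(k,R/b_k)=\int_\Q f(k)\,\E\bigl[|R(k)|^2G(k,R)\bigr]d^2k .
\end{equation}
Both sides are integrals of $G$ against measures which are finite over compact sets of $k$. Hence \eqref{eq:palm} holds for all Borel $G\ge0$.

The set $\Res$ is the zero set of $R$, and in $\Q$ the function $b_k$ has a simple zero at $k$ and no other zeros or poles. Taking $G(k,R)=\mathbf 1_{R(k)=0}$ shows that the zeros of $R$ are simple, so those of $R/b_k$ are $\Res\setminus\{k\}$. Applying \eqref{eq:palm} $n$ times, we obtain
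\begin{multline}\label{eq:palmn}
\E\sum_{\substack{k_1,\dots,k_n\in\Res\\ \text{distinct}}}G\Bigl(k_1,\dots,k_n,\frac{R}{b_{k_1}\cdots b_{k_n}}\Bigr)\\
=\int_{\Q^n}\prod_{i<j}|b_{k_j}(k_i)|^2\ \E\Bigl[G(k_1,\dots,k_n,R)\prod_jf(k_j)|R(k_j)|^2\Bigr]\prod_jd^2k_j .
\end{multline}
Here the $j$-th application replaces $R(k_i)$ by $b_{k_j}(k_i)R(k_i)$ for each $i<j$. For $G$ not depending on $R$, this is \eqref{eq:exact}.
\end{proof}

We prepare the proof of Theorem \ref{t:limit} by three lemmas. For $w\in\C_+$, put
\begin{align*}
S_\gamma(w)&=\frac{ia-m(z)}{ia+m(z)}, & z&=a^2+2c\gamma w &&\text{in regime (C)},\\
S_\gamma(w)&=\frac{e^{ia}-m(z)}{m(z)-e^{-ia}}, & z&=-2\cos a+2c\gamma w &&\text{in regime (A)}.
\end{align*}
These functions map $\C_+$ into the unit disc, so their laws are tight by Montel's theorem. The first lemma is a version of the classical diffusion approximation for transfer matrices; cf.\ \cite{Pa,KVV}, and see \cite{DL} for Dirac operators with white noise.

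\begin{lemma}\label{l:conv}
The functions $S_\gamma$ converge in distribution to a random holomorphic function $S$, whose law is the same in both regimes.
\end{lemma}

\begin{proof}
Describe a solution at the energy $z$ by a vector $Y=(Y_1,Y_2)^T$. In (C), set $\psi=Y_1e^{iax}+Y_2e^{-iax}$ and $\psi'=ia(Y_1e^{iax}-Y_2e^{-iax})$. In (A), require that $\psi_j=Y_1(n)e^{iaj}+Y_2(n)e^{-iaj}$ for $j=n,n+1$. With
\[
N_x=\begin{pmatrix}1&e^{-2iax}\\-e^{2iax}&-1\end{pmatrix},
\]
the two equations become
\begin{gather*}
dY=\bigl(i\gamma w\,dx-i\sqrt{2\gamma}\,dW\bigr)N_xY,\\
Y(n)-Y(n-1)=\bigl(i\gamma w-i\sqrt{2\gamma}\,\xi_n\bigr)N_nY(n-1).
\end{gather*}
The flux, $\Im(\psi'\bar\psi)$ or $\Im(\psi_{n+1}\bar\psi_n)$, equals $c(|Y_1|^2-|Y_2|^2)$ and is non-increasing. For the solution defining $m$ it is non-negative up to $L$, and $Y(0)$ is proportional to $(1,S_\gamma(w))^T$.

Let $M=M^\gamma_t(w)$ be the transfer matrix of $Y$ from $0$ to $t/\gamma$ (to $\lfloor t/\gamma\rfloor$ in (A)). We have $\det M=1$, and $\Delta=|M_{22}|^2-|M_{12}|^2\ge1$ by monotonicity of the flux. For $t\le\gamma L$, the point $S_\gamma(w)$ belongs to
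\begin{equation}\label{eq:disc}
\{s:\ |M_{21}+M_{22}s|\le|M_{11}+M_{12}s|\},
\end{equation}
which is the disc of radius $1/\Delta$ centred at $(M_{11}\bar M_{12}-M_{21}\bar M_{22})/\Delta$.

In both regimes $dM^\gamma_t=dX^\gamma_t\,M^\gamma_{t-}$, where $X^\gamma$ has independent increments. The averages of $e^{2iax}$ and $e^{4iax}$ over $[0,t/\gamma]$ tend to zero; on the lattice this uses $a\neq\pi/2$. By Lindeberg's functional central limit theorem, $X^\gamma$ converges, jointly in $w$, to
\[
X_t=iwt\,\sigma-i\sqrt2\begin{pmatrix}B_1&\bar B_2\\-B_2&-B_1\end{pmatrix},\qquad\sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Here $B_1$ and $B_2$ are independent real and complex Brownian motions with $\E|B_j(t)|^2=t$. On bounded time intervals, the expected quadratic variation of the martingale part of $X^\gamma$ and the total variation of its drift are bounded uniformly in $\gamma$. Under these bounds, convergence of the driving processes implies convergence of the solutions of a linear equation \cite[Theorem 5.4]{KP}. Thus $M^\gamma_t(w)$ converges in distribution, jointly for finitely many $w$, to the solution of the It\^o equation $dM=dX\,M$, $M_0=1$.

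For the limit, $\sigma\,dX+dX^*\sigma=-2\Im w\,dt$ and $dX^*\sigma\,dX=0$. Hence
\[
\frac{d\Delta}{dt}=2\Im w\,(|M_{12}|^2+|M_{22}|^2)\ge2\Im w\,\Delta,
\]
and the limiting disc has radius at most $e^{-2t\Im w}$. Consequently, every subsequential limit of $(S_\gamma(w_j))_{j\le n}$ can be coupled with the centres of the limiting discs so that the distances are at most $e^{-2t\Im w_j}$. As $t$ is arbitrary, all subsequential limits, in both regimes, have the same finite-dimensional distributions.
\end{proof}

For $|\alpha|<1$ and $w\in\C_+$, let
\[
\varphi_\alpha(s)=\frac{s-\alpha}{1-\bar\alpha s},\qquad \beta_w(\zeta)=\frac{\zeta-w}{\zeta-\bar w},\qquad g(\alpha)=\frac{|\alpha|^2}{1-|\alpha|^2}.
\]
The one-point law in the next lemma is well known in the theory of absorbing random media; see \cite{FM} and the references there.

\begin{lemma}\label{l:S}
Fix $w\in\C_+$ with $\Im w=y$. Then $S(w)$ has density
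\begin{equation}\label{eq:q}
\frac{2y}{\pi}\cdot\frac{e^{-2yg(\alpha)}}{(1-|\alpha|^2)^2},\qquad|\alpha|<1 .
\end{equation}
The function $\tilde S$ defined by $\varphi_{S(w)}\circ S=\beta_w\cdot(\varphi_{S(w)}\circ\tilde S)$ has the law of $S$ and is independent of $S(w)$.
\end{lemma}

\begin{proof}
Use regime (C) with $L=\infty$, and apply Theorem \ref{t:darboux} at $z=a^2+w/(2a)$. Write $m(z)=a(\hat u+i\hat v)$, so that $r=y/(2a^2\hat v)$. The density of $(\hat u,\hat v)$ is proportional to $\hat v^{-2}e^{-\Phi}$, and
\[
\Phi\longrightarrow y\,\frac{\hat u^2+\hat v^2+1}{2\hat v}=y\bigl(1+2g(\alpha)\bigr),\qquad\alpha=\frac{i-(\hat u+i\hat v)}{i+(\hat u+i\hat v)} .
\]
The total masses converge as well: after the Gaussian integration in $\hat u$, the integrand is dominated by a multiple of $\hat v^{-3/2}e^{-y\hat v/2-y/(4\hat v)}$ for large $a$. Since $\hat v^{-2}d\hat u\,d\hat v=4(1-|\alpha|^2)^{-2}d^2\alpha$, Scheff\'e's lemma gives \eqref{eq:q}. In particular, $|S|<1$ everywhere, by the maximum principle.

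Let $\tilde S_\gamma$ be built from $\tilde m$ in the same way as $S_\gamma$ from $m$. It has the law of $S_\gamma$ and is independent of $S_\gamma(w)$. The fraction $(m-m(z))/(m-\overline{m(z)})$ equals $\varphi_{S_\gamma(w)}\circ S_\gamma$ up to a unimodular constant, and the same constant appears on the left of \eqref{eq:schur}. Replacing $\tilde m$ by $\tilde m-r$ changes $\tilde S_\gamma$ by at most $2r/a$, which tends to $0$ in probability. Hence every joint subsequential limit $(S,\tilde S)$ of $(S_\gamma,\tilde S_\gamma)$ satisfies the relation in the statement, and inherits the laws and the independence.
\end{proof}

\begin{lemma}\label{l:det}
For every $|\alpha|<1$, the solutions of $S(w)=\alpha$ form a determinantal point process with kernel $K_{g(\alpha)}$.
\end{lemma}

\begin{proof}
Put $F=\varphi_\alpha\circ S$, $g=g(\alpha)$ and $\theta(w)=\pi^{-1}e^{-2g\Im w}$. We proceed in three steps.

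\smallskip
\emph{Conditional laws.} Apply Lemma \ref{l:KR} to $S$ with $\Psi(w)=G(w,(\varphi_{S(w)}\circ S)/\beta_w)$, where $G$ is bounded, continuous and compactly supported in $w$. Differentiating the relation in Lemma \ref{l:S}, we see that if $S(w)=\lambda$, then
\[
|S'(w)|=\frac{1-|\lambda|^2}{2\Im w}\,|\varphi_\lambda(\tilde S(w))| .
\]
Together with \eqref{eq:q} and independence, this gives, for almost every $|\lambda|<1$,
\[
I(\lambda)=\int_{\C_+}\frac{e^{-2g(\lambda)\Im w}}{2\pi\Im w}\,\E\bigl[|\varphi_\lambda(S(w))|^2\,G(w,\varphi_\lambda\circ S)\bigr]d^2w .
\]
Both sides are continuous, so we may take $\lambda=\alpha$, where $I(\alpha)=\E\sum_{F(w)=0}G(w,F/\beta_w)$. Exactly as after \eqref{eq:palm}, the identity extends to Borel $G\ge0$, implies that the zeros of $F$ are simple, and can be iterated. By Cauchy's formula,
\[
\prod_j\frac1{2\Im w_j}\prod_{j<l}|\beta_{w_l}(w_j)|^2=\det[\mathcal L(w_j,w_l)],\qquad \mathcal L(z,w)=\frac{i}{z-\bar w}.
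\]
The analogue of \eqref{eq:palmn} is therefore
\begin{multline}\label{eq:palmS}
\E\sum_{\substack{w_1,\dots,w_n\\ \text{distinct zeros of }F}}G\Bigl(w_1,\dots,w_n,\frac F{\beta_{w_1}\cdots\beta_{w_n}}\Bigr)\\
=\int_{\C_+^n}\det[\mathcal L(w_j,w_l)]\ \E\Bigl[G(w_1,\dots,w_n,F)\prod_j\theta(w_j)|F(w_j)|^2\Bigr]\prod_jd^2w_j .
\end{multline}

For a compact rectangle $\Lambda\subset\C_+$, let $F_\Lambda$ be $F$ divided by the factors $\beta_w$ of all its zeros in $\Lambda$, and let $d\mu_\Lambda=\mathbf 1_\Lambda\theta|F_\Lambda|^2d^2w$. In \eqref{eq:palmS}, multiply $G$ by the indicator that all $w_j$ lie in $\Lambda$ and the last argument has no zeros in $\Lambda$. The left side then sees only the event that $F$ has exactly $n$ zeros in $\Lambda$, and its last argument is $F_\Lambda$. On the right side, the law of $F$ is restricted to an event which does not depend on $n$. It follows that, conditionally on $F_\Lambda$, the zeros in $\Lambda$ have the law proportional to
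\begin{equation}\label{eq:Lens}
\sum_{n\ge0}\frac1{n!}\det[\mathcal L(w_j,w_l)]_{j,l=1}^n\,d\mu_\Lambda(w_1)\cdots d\mu_\Lambda(w_n).
\end{equation}

By Macchi's theorem \cite{Ma}, a law of the form \eqref{eq:Lens} with a continuous positive semidefinite kernel is determinantal with respect to $\mu_\Lambda$, with kernel $\mathcal L(1+\mathcal L)^{-1}$. Now $\mathcal L(z,w)=\langle e_z,e_w\rangle$, where $e_z(t)=e^{itz}\in L^2(0,\infty)$. So this kernel equals
\[
\langle(1+T_\Lambda)^{-1}e_z,e_w\rangle,\qquad T_\Lambda=\int\langle\,\cdot\,,e_s\rangle e_s\,d\mu_\Lambda(s).
\]
Thus the correlation functions of the zeros of $F$ are given in $\Lambda$ by
\begin{equation}\label{eq:rhoL}
\rho_n(w_1,\dots,w_n)=\E\Bigl[\det\bigl[\langle(1+T_\Lambda)^{-1}e_{w_j},e_{w_l}\rangle\bigr]\prod_j\theta(w_j)|F_\Lambda(w_j)|^2\Bigr].
\end{equation}

\smallskip
\emph{$F$ is a Blaschke product.} Let $\Lambda$ increase to $\C_+$ along a sequence. The functions $|F_\Lambda|$ increase, and they are at most $1$ by the Schwarz lemma. By Harnack's theorem, $-\log|F_\Lambda|$ decreases to a harmonic function $U$ with $0\le U\le-\log|F|$.

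The density \eqref{eq:q} is rotation invariant, and the average of $\log|\varphi_\alpha|$ over the circle $|s|=\varrho$ is $\log\max(\varrho,|\alpha|)\ge\log\varrho$. Also, $\tau=2y\,g(S(w))$ is a standard exponential variable, where $y=\Im w$. Therefore
\[
\E U(w)\le-\E\log|S(w)|=\tfrac12\,\E\log(1+2y/\tau).
\]
The right side tends to $0$ as $y\to0$ and is $o(y)$ as $y\to\infty$. Since $\E U$ is non-negative and harmonic, its Herglotz representation has neither a boundary measure nor a linear term. So $U=0$ almost surely, and $|F_\Lambda|\uparrow1$ on $\C_+$.

\smallskip
\emph{The kernel.} By monotone convergence and Plancherel's theorem, almost surely, for all $\phi\in L^2(0,\infty)$,
\[
\langle T_\Lambda\phi,\phi\rangle\ \uparrow\ \int_{\C_+}|\langle\phi,e_s\rangle|^2\theta(s)\,d^2s
=2\int_0^\infty\!\!\int_0^\infty|\phi(t)|^2e^{-2(t+g)y}\,dy\,dt=\int_0^\infty\frac{|\phi(t)|^2}{t+g}\,dt .
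\]
An increasing sequence of bounded non-negative forms with a densely defined limit converges in the strong resolvent sense \cite{Si}. Hence $(1+T_\Lambda)^{-1}$ converges strongly to multiplication by $(t+g)/(1+t+g)$, which is not random.

By Hadamard's inequality, the expression under the expectation in \eqref{eq:rhoL} is at most $\prod_j(2\pi\Im w_j)^{-1}$. We can thus pass to the limit, and find that $\rho_n$ is the determinant of the kernel
\[
\sqrt{\theta(z)\theta(w)}\int_0^\infty\frac{t+g}{1+t+g}\,e^{it(z-\bar w)}dt=e^{-ig\Re z}\,K_g(z,w)\,e^{ig\Re w}.
\]
The outer factors cancel in the determinant. The same bound shows that the correlation functions determine the law.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:limit}]
Put $k=a+\gamma w$. The equation defining $\Res$ takes the form $S_\gamma(w_\gamma(w))=\alpha_\gamma(w)$, where $w_\gamma$ is holomorphic, $w_\gamma(w)\to w$ locally uniformly, and
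\[
\alpha_\gamma(w)=\frac{ia-ik-h}{ia+ik+h}\quad\text{in (C)},\qquad
\alpha_\gamma(w)=\frac{e^{ia}-e^{ik}-h}{e^{ik}+h-e^{-ia}}\quad\text{in (A)}.
\]
In both cases $\alpha_\gamma\to\alpha=-\eta/(i+\eta)$ locally uniformly, and $g(\alpha)=\eta^2$. By Skorokhod's theorem we may assume that the convergence in Lemma \ref{l:conv} is almost sure. The function $S-\alpha$ does not vanish identically, by \eqref{eq:q}. Hurwitz's theorem now shows that the rescaled points of $\Res$ converge vaguely to the zeros of $S-\alpha$, and Lemma \ref{l:det} identifies their law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:two}]
Let $M$ be the transfer matrix of the whole wire, as in Lemma \ref{l:conv}, evaluated at $w_\gamma(w)$. The conditions in the two leads are $Y_2(0)=\alpha_\gamma Y_1(0)$ and $Y_1(L)=\alpha'_\gamma Y_2(L)$, where $\alpha'_\gamma\to0$ locally uniformly. Since $\det M=1$ and $|M_{22}|\ge1$, they are compatible exactly when
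\begin{equation}\label{eq:two}
\Bigl(\frac{M_{12}}{M_{22}}-\alpha'_\gamma\Bigr)\Bigl(\frac{M_{21}}{M_{22}}+\alpha_\gamma\Bigr)+\frac1{M_{22}^2}=0 .
\end{equation}
The number $-M_{21}/M_{22}$ is the ratio $Y_2(0)/Y_1(0)$ for the solution with $Y_2(L)=0$. This solution has non-negative flux, so the ratio lies in all the discs \eqref{eq:disc} and converges to $S$, as in Lemma \ref{l:conv}. For a deterministic $\omega$ with $|\omega|=1$, the function $\omega M_{12}/M_{22}$ is the same object for the reflected wire, and converges to a copy $S^*$ of $S$. The two limits are independent, because for $2t<\gamma L$ the approximating discs depend on disjoint parts of the potential.

Finally, $|M_{22}|^{-2}\le1$ is at most the radius of each disc \eqref{eq:disc}. It thus tends to $0$ in probability, locally uniformly by Montel's theorem. So $\omega$ times the left side of \eqref{eq:two} converges in distribution to $S^*(\alpha-S)$. Hurwitz's theorem and Lemma \ref{l:det} finish the proof.
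\end{proof}

\begin{proof}[Proof of Corollary \ref{c:moments}]
We have $R(a+\gamma w)=S_\gamma(w_\gamma(w))+O(\gamma/a)$, with a deterministic constant on compact sets. The limit in question is therefore $\E\prod_jS(z_j)\overline{S(w_j)}$. By \eqref{eq:palmS} with $\alpha=0$, Lemma \ref{l:det} and continuity, the identity
\[
\det[\mathcal L(z_j,w_l)]\ \E\prod_{j=1}^nS(z_j)\overline{S(w_j)}=\det[\pi K_0(z_j,w_l)]
\]
holds when $z_j=w_j$ for all $j$. Both sides are holomorphic in the $z_j$ and antiholomorphic in the $w_j$, so it holds everywhere.
\end{proof}

\begin{thebibliography}{EGNT}

\bibitem[Bu]{Bu} Bufetov, A.~I. The conditional measures for the determinantal point process with the Bergman kernel. Preprint, 2021.

\bibitem[Cr]{Cr} Crum, M.~M. Associated Sturm--Liouville systems. Quart.\ J.\ Math.\ Oxford 6 (1955), 121--127.

\bibitem[DL]{DL} Dumaz, L.; Labb\'e, C. The 1d stochastic Dirac operator. arXiv:2611.25233

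\bibitem[EGNT]{EGNT} Eckhardt, J.; Gesztesy, F.; Nichols, R.; Teschl, G. Weyl--Titchmarsh theory for Sturm--Liouville operators with distributional potentials. Opuscula Math.\ 33 (2013), 467--563.

\bibitem[F1]{F1} Fyodorov, Y.~V. Reflection resonances in the one-dimensional Anderson localization: finite-length statistics, Wigner time delay, and boundary eigenfunctions. arXiv:2608.15562

\bibitem[F2]{F2} Fyodorov, Y.~V. The $N$-channel white-noise Schr\"odinger operator in all three Dyson classes. I. Explicit stationary admittance distribution, density of states and outgoing Kontsevich matrix Airy integrals. arXiv:2611.21067

\bibitem[FK]{FK} Fyodorov, Y.~V.; Khoruzhenko, B.~A. Systematic analytical approach to correlation functions of resonances in quantum chaotic scattering. Phys.\ Rev.\ Lett.\ 83 (1999), 65--68.

\bibitem[FM]{FM} Fyodorov, Y.~V.; Meibohm, J. Density of reflection resonances in one-dimensional disordered Schr\"odinger operators. arXiv:2511.13574

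\bibitem[GY]{GY} Georgii, H.-O.; Yoo, H.~J. Conditional intensity and Gibbsianness of determinantal point processes. J.\ Stat.\ Phys.\ 118 (2005), 55--84.

\bibitem[GS]{GS} Gurevich, E.; Shapiro, B. Statistics of resonances in one-dimensional disordered systems. Lith.\ J.\ Phys.\ 52 (2012), 115--125.

\bibitem[Kl]{Kl} Klopp, F. Resonances for large one-dimensional ``ergodic'' systems. Anal.\ PDE 9 (2016), 259--352.

\bibitem[Ko]{Ko} Kozhan, R. Rank one non-Hermitian perturbations of Hermitian $\beta$-ensembles of random matrices. arXiv:1510.04456

\bibitem[KVV]{KVV} Kritchevski, E.; Valk\'o, B.; Vir\'ag, B. The scaling limit of the critical one-dimensional random Schr\"odinger operator. Comm.\ Math.\ Phys.\ 314 (2012), 775--806.

\bibitem[KS]{KS} Kunz, H.; Shapiro, B. Statistics of resonances in a semi-infinite disordered chain. Phys.\ Rev.\ B 77 (2008), 054203.

\bibitem[KP]{KP} Kurtz, T.~G.; Protter, P. Weak limit theorems for stochastic integrals and stochastic differential equations. Ann.\ Probab.\ 19 (1991), 1035--1070.

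\bibitem[Ma]{Ma} Macchi, O. The coincidence approach to stochastic point processes. Adv.\ Appl.\ Probab.\ 7 (1975), 83--122.

\bibitem[MY]{MY} Matsumoto, H.; Yor, M. A relationship between Brownian motions with opposite drifts via certain enlargements of the Brownian filtration. Osaka J.\ Math.\ 38 (2001), 383--398.

\bibitem[OY]{OY} O'Connell, N.; Yor, M. Brownian analogues of Burke's theorem. Stochastic Process.\ Appl.\ 96 (2001), 285--304.

\bibitem[Pa]{Pa} Papanicolaou, G.~C. Wave propagation in a one-dimensional random medium. SIAM J.\ Appl.\ Math.\ 21 (1971), 13--18.

\bibitem[PV]{PV} Peres, Y.; Vir\'ag, B. Zeros of the i.i.d.\ Gaussian power series: a conformally invariant determinantal process. Acta Math.\ 194 (2005), 1--35.

\bibitem[Si]{Si} Simon, B. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. J.\ Funct.\ Anal.\ 28 (1978), 377--385.

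\bibitem[TF]{TF} Titov, M.; Fyodorov, Y.~V. Time-delay correlations and resonances in one-dimensional disordered systems. Phys.\ Rev.\ B 61 (2000), R2444--R2447.

\end{thebibliography}
\end{document}
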